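# Near-critical chaos for iid matrices: the full window under a finite fourth moment

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cai, Fang and Guo proved that characteristic polynomials of complex iid matrices converge to critical Gaussian multiplicative chaos. They assume that all moments are finite and that the exponent is within $O((\log N)^{-1/2})$ of the critical value. We prove the convergence assuming only a finite fourth moment. The exponent may approach the critical value from below at any rate, and from above at any rate $o(1/\log\log N)$. This window is sharp. We also obtain the second-order upper bound for the maximum of the characteristic polynomial.

## 1. Results

Let $A=N^{-1/2}(\xi_{ab})_{a,b\le N}$, where the entries are independent copies of a fixed complex variable with
$$\mathbb E\xi=\mathbb E\xi^2=0,\qquad \mathbb E|\xi|^2=1,\qquad \kappa:=\mathbb E|\xi|^4-2<\infty .$$
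Throughout, $K$ is a closed disc centred at $0$ inside the unit disc $\mathbb D$. Put
$$t=\tfrac12\log N,\qquad \psi(z)=1-|z|^2,\qquad Y(z)=\sqrt2\Big[\log|\det(A-z)|+\tfrac N2\psi(z)\Big],$$
and $\bar Y=Y-\frac{\sqrt2}4(1-\kappa\psi^2)$.

Let $G_\kappa$ be the centred Gaussian field on $\mathbb D$ with covariance $-\log|z-w|+\frac\kappa2\psi(z)\psi(w)$. For a field $X$ with circle averages $X_s$ at radius $e^{-s}$, let
$$\mathcal M(X)=\lim_{s\to\infty}(2s-X_s)e^{2X_s-2s}\,dz .$$
The derivative-normalised critical chaos of $G_\kappa$ is $D_\kappa=e^{-\kappa\psi^2}\mathcal M(G_\kappa)$.

For $\gamma=2-\lambda/\sqrt t$ and $q=\sqrt2\gamma$, define
$$Z_N(\lambda)=\sqrt t\,\frac{e^{\gamma Y(z)}}{\mathcal N_\gamma(z)}\,dz,\qquad \mathcal N_\gamma=N^{q^2/8}c_q\,e^{q(q-2)\kappa\psi^2/8},\qquad c_q=\frac{(2\pi)^{q/4}}{G_{\rm Barnes}(1+q/2)} .$$
With $\Phi$ the standard normal distribution function, let
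$$F(\lambda)=\sqrt{2/\pi}\,e^{-\lambda^2/2}+2\lambda\Phi(\lambda).$$

### Previous results

The following matrix results all assume that every moment of $\xi$ is finite.

- Cipolloni and Landon [CL] proved convergence to subcritical chaos for fixed $\gamma<2$; the Ginibre case is in [BDHK]. They also proved that $\mathbb Ee^{\gamma Y(z)}=(1+o(1))\mathcal N_\gamma(z)$, uniformly for $z\in K$ and bounded $\gamma\ge0$.
- Cai, Fang and Guo [CFG] proved $Z_N(\lambda)\Rightarrow F(\lambda)D_\kappa$ for $\lambda$ in a fixed compact interval, jointly with the field and with height marks. They do not cover growing $\lambda$. To my knowledge this is the best previous result at criticality.
- The maximum satisfies $\max_KY=(2+o_P(1))t$ [La, CL2].

Analogues of the larger window are known for branching random walk [Pa] and, from below, for continuum Gaussian chaos [APS].

### New results

Call $(\lambda_N)$ *admissible* if $\gamma_N=2-\lambda_N/\sqrt t$ satisfies
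$$\gamma_N\to2\qquad\text{and}\qquad(\gamma_N-2)_+\log\log N\to0 .$$

**Theorem 1.** Assume only $\mathbb E|\xi|^4<\infty$. For every admissible sequence,
$$Z_N(\lambda_N)/F(\lambda_N)\Longrightarrow D_\kappa$$
weakly on each $K$. The convergence is joint for finitely many admissible sequences, and joint with $\int\varphi\bar Y\Rightarrow G_\kappa(\varphi)$ for finitely many $\varphi\in C_c^\infty(\mathbb D)$. All the limits are built from the same field.

**Corollary 2.** Under the same hypothesis, the following hold.

(a) Jointly with the limits above, the curve $Z_N(\cdot)$ converges to $F(\cdot)D_\kappa$ uniformly on compact intervals, and
$$Z_N(0)(dz)\,\delta_{(2t-Y(z))/\sqrt t}(du)\Longrightarrow\sqrt{2/\pi}\,D_\kappa(dz)\,ue^{-u^2/2}1_{u>0}\,du .$$

(b) $2t-O_P(\log t)\le\max_KY\le2t-\frac34\log t+\log\log t+O_P(1)$.

(c) For no $c>0$ does Theorem 1 extend to the family of exponents $\gamma_N=2+s/\log t$, $0<s<c$.

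Part (c) shows that the upper end of the window is sharp. By [CL], the condition $\gamma_N\to2$ cannot be dropped. A finite fourth moment is needed even to define the limit.

We use the explicit normaliser $\mathcal N_\gamma$ and an explicit centring where [CFG] use expectations. We do not claim asymptotics for these expectations when higher moments are infinite.

### Method and credit

Section 2 treats Ginibre matrices. It uses the barrier and second-moment method of [Be, Po, CFG], together with a new approximate Markov property.

Section 3 compares $A$ directly with a Ginibre matrix, without moment matching or Dyson Brownian motion. The interpolation is that of [KY], and the treatment of third moments resembles the unmatched indices of [SX]. Replacing a few rows using only two moments also appears in [Hi]. The new points are to compute the fourth-cumulant term from approximate unitary invariance, and to bound the Taylor remainder with no loss in $N$.

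### Quoted facts

Besides the moment formula of [CL] and standard inequalities, we use the following.

**(Q1)** For Ginibre matrices, the centred smooth averages of $Y$ converge jointly to those of $G_0$ [RV].

**(Q2)** For $X=G_\kappa$, the limit $\mathcal M(X)$ exists in probability. Moreover $e^{2X_s-2s}dz\to0$ in probability, and $\inf_{s,\,z\in K}(2s-X_s)>-\infty$ almost surely. This is proved in [Po] for the Dirichlet free field, and $G_\kappa$ can be coupled to differ from that field by a continuous function. The measure $\mathcal M(X)$ charges every open set and no fixed circle [Po, CFG]. Consequently $\mathcal M(X+\phi)=e^{2\phi}\mathcal M(X)$ for continuous $\phi$.

**(Q3)** The infinite Ginibre process of intensity $N/\pi$ is stationary and determinantal. Its projection kernel satisfies $|P(x,y)|=\frac N\pi e^{-N|x-y|^2/2}$. Its squared moduli, multiplied by $N$, are distributed as independent variables $\Gamma_j\sim\mathrm{Gamma}(j)$, $j\ge1$. For the Ginibre matrix the same holds with $j\le N$ (Kostlan; see [HKPV]). The infinite process dominates the finite one [Go], so they can be coupled to agree on $K$ with probability $1-O(e^{-cN})$.

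**(Q4)** Let $s_{\min}$ be $N$ times the least singular value of $A-z$. Uniformly for $z\in K$, we have $\mathbb P(s_{\min}\le y)\le C(y+N^{-1/3})$ [JS, Theorem 1.1]. Also $\mathbb P(s_{\min}\le N^{-B})\le CN^{-10}$ for some $B$ [TV, Theorem 2.1].

Set
$$\mu_N=e^{\gamma^2\kappa\psi^2/4}\frac{Z_N(\lambda)}{F(\lambda)}=\frac{\sqrt t}{F(\lambda)}\,\frac{e^{\gamma\bar Y}}{N^{q^2/8}c_qe^{-q/4}}\,dz .$$
Theorem 1 says that $(\mu_N,\bar Y)\Rightarrow(\mathcal M(G_\kappa),G_\kappa)$.

## 2. Ginibre matrices

**Proposition 3.** Theorem 1 holds for Ginibre matrices. Moreover $\limsup_N\mathbb E\mu_N(K)^p<\infty$ for some $p>0$.

### 2.1 Local statistics

Fix $r_0$ smaller than a third of the distance from $K$ to $\partial\mathbb D$. Let $Y_k(z)$ be the average of $Y$ over the circle of radius $r_k=r_0e^{-k}$ about $z$. Put
$$n=\lfloor t-300\log t\rfloor,\quad M=Nr_n^2\asymp t^{600},\quad S_k=Y_k-Y_0,\quad x_k=2k-S_k,\quad \Delta=Y-Y_n .$$
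Write $\operatorname{Lin}f=\sum_if(\lambda_i)-\frac N\pi\int f$, the sum being over the eigenvalues. Then
$$S_k(z)=\sqrt2\operatorname{Lin}\big[\log(|\cdot-z|\vee r_k)-\log(|\cdot-z|\vee r_0)\big],$$
and $\Delta$ has the same form. By (Q3) we may use the infinite process until §2.4.

For real compactly supported $f$,
$$\log\mathbb Ee^{\operatorname{Lin}f}\le\tfrac12e^{2\|f\|_\infty}\operatorname{Var}\operatorname{Lin}f,\qquad \operatorname{Var}\operatorname{Lin}f\le\tfrac1{4\pi}\|\nabla f\|_2^2 .\tag{1}$$
The second bound follows from $\operatorname{Var}\operatorname{Lin}f=\frac12\iint|f(x)-f(y)|^2|P(x,y)|^2$.

For the first bound (compare [BD]), take a projection $P$ of finite rank. The tilt by $e^{s\sum f}$ is determinantal, with kernel the orthogonal projection $Q$ onto $e^{sf/2}\operatorname{ran}P$. The tilted variance is $\|(1-Q)fQ\|_{HS}^2$, and
$$(1-Q)fQ=(1-Q)e^{sf/2}(1-P)fPe^{-sf/2}Q .$$
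Integrate twice in $s$, then let the rank tend to infinity.

Next define
$$\mathcal L_M(\theta)=\sum_{j\le M}\log\mathbb E\exp\Big(\tfrac\theta{\sqrt2}(\log\Gamma_j-\mathbb E\log\Gamma_j)\Big).$$
The $j$th term is $\theta^2/(4j)+O(j^{-2})$.

**Lemma 4 (one point).** Let $\Sigma=\sum_{k<n}\theta_k(S_{k+1}-S_k)+\theta\Delta$, with $|\theta_k|\le20$ and $-1\le\theta\le20$. Then
$$\log\mathbb Ee^\Sigma=\tfrac12\sum\theta_k^2+\mathcal L_M(\theta)+O(M^{-1/3}).$$
Under the tilt by $e^\Sigma$, the increments of $S$ can be coupled with independent normals of means $\theta_k$ and variance one. The sum of the absolute differences then has mean $O(M^{-1/6})$.

*Proof.* By (Q3), each of these variables is a sum over $j$ of centred truncations of $2^{-1/2}\log\Gamma_j$. The truncation points are $M_k=Nr_k^2$. The summands remain independent under the tilt.

Call $j$ exceptional if $|j-M_k|\le M_k^{2/3}$ for some $k$. Such a $j$ contributes $O(1/j)$ to the log-Laplace transform, to the tilted means and to the variances. The total from the indices near $M_k$ is $O(M_k^{-1/3})$.

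For any other $j$, the variable $\Gamma_j$ lies between the same truncation points as $j$, except with probability $e^{-c(j\vee M)^{1/3}}$. The indices $j\le M$ therefore give $\mathcal L_M(\theta)$.

An index $j\in(M_{k+1},M_k)$ contributes only to the $k$th increment. It has tilted mean $\theta_k/(2j)+O(j^{-2})$, variance $1/(2j)+O(j^{-2})$ and third absolute moment $O(j^{-3/2})$. Over this block $\sum1/(2j)=1+O(M_k^{-1/3})$. Summation and the $L^1$ Berry–Esseen theorem finish the proof. ∎

**Lemma 5 (approximate Markov property).** Let $D\in\{12,200\}$, let $j<m\le n$ with $m$ large, and suppose $|z-w|\ge m^Dr_j$. Put
$$U=\big((S_k(z))_{k\le j},\,(S_k(w))_{k\le m},\,\Delta(w)\big),\qquad V=\big((S_k(z)-S_j(z))_{j<k\le m},\,\Delta(z)\big).$$
There are independent $U'\overset d=U$ and $V'\overset d=V$ such that $\|(U,V)-(U',V')\|_\infty\le m^{-D/4}$ with probability at least $1-e^{-m^2}$.

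*Proof.* We first modify the test functions. In $V$, replace $S_j$ by $S_{j+m^{-D}}$. Make each test function centred at $w$ constant on $B(z,r_j)$, by a smooth cutoff inside $B(z,2r_j)$.

Each change has supremum norm and Dirichlet norm $O(m^{-D/2})$. By (1), all coordinates move by at most $m^{-D/4}/4$, except with probability $Cm\exp(-cm^{D/4})$.

The test functions of $V$ are now supported in a disc $B=B(z,r)$. Those of $U$ are constant on $B(z,r+d)$, where $Nd^2\ge t^4$.

Let $f$ and $f'$ be real linear combinations of the first and second family. Put $a=e^{if}$ and $b=e^{if'}$, and let $b_0$ be the value of $b$ near $z$. With $T_a=PaP$ acting on $\operatorname{ran}P$, we have $\mathbb E\prod a(\lambda_i)=\det T_a$. Since $(a-1)(b-b_0)=0$,
$$T_{ab}-T_aT_b=-P(a-1)\,1_BP(b-b_0)P .$$
The right side is a product of two Hilbert–Schmidt operators, and its trace norm is at most $4Ne^{-Nd^2/2}$.

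The determinant is $1$-Lipschitz in trace norm on contractions, because the adjugate of a contraction is a contraction. Hence the joint characteristic function factorises up to a uniform error $4Ne^{-t^4/2}$.

Add independent Gaussian noise of standard deviation $1/N$ to each of the $O(t)$ coordinates. By Fourier inversion, the joint density differs from the product density by at most $e^{O(t^2)-t^4/2}$. Both laws give mass at most $e^{-N}$ to the complement of a cube of side $N^2$, by Lemma 4 and (1). Their total variation distance is therefore at most $e^{-t^3}$. Couple them optimally, then remove the noise and the modifications. ∎

### 2.2 A second moment

Put $\alpha=2-\gamma$, so that $\alpha_-=(\gamma-2)_+$. Set
$$\bar\gamma=\min(\gamma,2),\qquad v_k=e^{\bar\gamma S_k-\bar\gamma^2k/2}\le e^{2k-\bar\gamma x_k},\qquad \Theta_0=e^{\gamma\Delta-\mathcal L_M(\gamma)} .$$
By Lemma 4 there is a constant $C_2$ with $\mathbb E[(v_n/v_s)\Theta_0^2]\le n^{C_2-10}$ for all $s\le n$.

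Consider two scales $s<m\le n$ with $m$ large, and put $L=(C_2+410)\log m$. Set $\Theta=1$ if $m<n$, and $\Theta=\min(\Theta_0,n^{C_2})$ if $m=n$.

Let $J\ge0$ be a function of $x=(x_k)_{k\le m}$ with two properties:

- $J$ and its local Lipschitz constant are at most $C(m^2+\|x\|_\infty)$.
- $J$ vanishes unless $x_k\ge-5\log m$ for $k\le s$ and $x_k\ge L$ for $s\le k\le m$.

Let $\bar J((x_k)_{k\le s})$ be the mean of $(v_m/v_s)\Theta J$ over an independent copy of $\Delta$ and the increments after $s$.

**Lemma 6.** For bounded $f$, we have $\mathbb E\big(\int_Kf\,(v_m\Theta J-v_s\bar J)\,dz\big)^2\le Cm^{-2}$.

*Proof.* Let $W=v_m\Theta J-v_s\bar J$. Its $L^8$ norm is at most $e^{Cm}$, so events of probability $e^{-m^2/2}$ can be ignored. In particular we may assume $\|x\|_\infty\le m^2$.

Then $|W|\le Cm^2\tilde W$, where $\tilde W=v_m\Theta1_{E_m}+v_s1_{E_s}$. Here $E_k$ is the event that the constraints in $J$, each lowered by one, hold up to time $k$.

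Let $\rho=|z-w|$, and let $j\ge0$ be the least integer with $m^{12}r_j\le\rho$. Then $e^{2j}\le Cm^{24}\rho^{-2}$.

Consider the term of $\tilde W(z)$ with index $k\in\{s,m\}$, and let $i\le k$. The constraint at time $i$ bounds $v_i(z)$ deterministically. If $j\le i<k$, Lemma 5 shows that the remaining factor, multiplied by $\tilde W(w)$, has bounded mean. If $i=k$, the remaining factor is $1$ or $\Theta$.

*Near pairs, $\rho\le m^{200}r_s$.* Take $i=\min(k,\max(j,s))$, so that $x_i\ge L-1$. Then
$$\mathbb E\tilde W(z)\tilde W(w)\le Cm^{400+C_2}e^{-L}\min(\rho^{-2},e^{2m}).$$
These pairs contribute $O(m^{-5})$.

*Far pairs, $\rho>m^{200}r_s$.* Here $j\le s$. Taking $i=j$ gives $\mathbb E\tilde W(z)\tilde W(w)\le Cm^{34}\rho^{-2}$. Now apply Lemma 5 at scale $s$ with $D=200$. For the independent pair, $W(z)$ has conditional mean zero given $U'$, while $W(w)$ is a function of $U'$. Hence
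$$|\mathbb EW(z)W(w)|\le Cm^{4-50}m^{34}\rho^{-2}.$$
These pairs contribute $O(m^{-11})$. ∎

### 2.3 Iteration over scales

**The survival function.** Let $p_\tau(x)$ be the probability that Brownian motion with drift $\alpha$, started at $x$, stays positive for time $\tau$. By convention $p_0\equiv1$. Define
$$a=F(\alpha\sqrt n)/\sqrt n,\qquad h_s(x)=a^{-1}e^{-\alpha_-x-\alpha_-^2s/2}p_{n-s}(x).$$
Then $v_sh_s(x_s)=a^{-1}e^{\gamma S_s-\gamma^2s/2}p_{n-s}(x_s)$.

For $x>0$ and $y=\alpha\sqrt\tau-x/\sqrt\tau$, the reflection principle gives
$$p_\tau'(x)=\tau^{-1/2}e^{-2\alpha x}\big[F(y)+2x\tau^{-1/2}\Phi(y)\big].\tag{2}$$
We have $F(y)\asymp1+y$ for $y\ge0$, and $F(y)\sim\sqrt{2/\pi}\,e^{-y^2/2}y^{-2}$ as $y\to-\infty$. Also $F'=2\Phi\le C(1+y_-)F$. For $s\le n/2$ it follows that
$$0\le p'_{n-s}(x)\le Ca\,e^{-\alpha x+\alpha_-^2s/2}(1+\alpha_-x).\tag{3}$$
For $\alpha\ge0$, this holds because the bracket in (2) equals $2\Phi'(y)+2\alpha\sqrt\tau\,\Phi(y)$. For $\alpha<0$, use $e^{-2\alpha x-y^2/2}=e^{-\alpha x-\alpha^2\tau/2-x^2/(2\tau)}$.

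These formulas have four consequences:

- $h_s+|h_s'|\le C(1+|x|)$ for $s\le n/2$.
- $h_n(x)\le Cn^{3/2}e^{-\alpha_-x}$.
- For fixed $s$, $h_s(x)\to x_+$ locally uniformly as $N\to\infty$.
- $a\sim F(\lambda)/\sqrt t$.

For bounded $f$, put
$$I_s=\int_Kfv_sh_s(x_s)\quad(s\le n/2),\qquad I_n=\int_Kfv_n\Theta_0h_n(x_n).$$

**A global barrier.** For a large integer $R$, let $\mathcal E_R$ be the event that $x_k(z)\ge-4\log(R+k)$ for all $k\le n$ and $z\in K$. We claim
$$\mathbb P(\mathcal E_R^c)\le C/R.\tag{4}$$
If $|z-w|\le r_k$, then (1) shows that $S_k(z)-S_k(w)$ has subexponential norm at most $C(|z-w|/r_k)^{1/2}$. Cover $K$ by $Ck^4e^{2k}$ discs of radius $cr_kk^{-2}$, with $c$ small.

By chaining, the oscillation of $S_k$ on one disc exceeds $\log(R+k)$ with probability at most $C(R+k)^{-3(k+1)}$. By Lemma 4, the value at its centre exceeds $2k+3\log(R+k)$ with probability at most $Ce^{-2k}(R+k)^{-6}$. Summing over discs and scales gives (4).

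Write $[y]=\min(y_+,1)$ and
$$B_s=\Big[1+\min_{k\le s}\big(x_k+4\log(R+k)\big)\Big].$$
Thus $B_s=1$ on $\mathcal E_R$. Let $\mathbb E^0$ denote expectation when $x$ is a standard Brownian motion. For $s\ge R$,
$$\mathbb E^0B_s\le Cs^{-1/2}\log s,\qquad \mathbb E^0B_s|x_s|\le C\log R.\tag{5}$$
The first bound is the ballot estimate for a flat barrier.

For the second, follow the mean of $x_k+4\log(R+k)+1$, killed when it becomes negative. It starts at $4\log R+1$. The undershoots add $O(1)$ in total. The motion of the barrier adds at most $\sum_k\frac{4}{R+k}\cdot\frac{C\log(R+k)}{\sqrt{k+1}}=O(1)$.

**One step.** Suppose $R\le s\le\sqrt n$ and $s<m\le s^4$, where $m\le\sqrt n$ or $m=n$. For large $R$ and $N$ we have $L^2\le s$ and $\alpha_-L\le1$. We claim
$$\mathbb E\big[|I_m-I_s|;\mathcal E_R\big]\le Cs^{-1/3}+C\alpha_-\log m\,\log R.\tag{6}$$
Apply Lemma 6 with
$$J=B_s\Big[\min_{s\le k\le m}x_k-L\Big]h_m(x_m)\le B_mh_m(x_m).$$
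By the choice of $C_2$, the cap on $\Theta_0$ costs $O(1/m)$. It remains to bound
$$\mathbb E\,v_m\Theta(B_mh_m-J)\qquad\text{and}\qquad\mathbb E\,v_s|\bar J-B_sh_s| .$$
By Lemma 4, at a further cost $O(1/m)$, we may take $S$ to be a Brownian motion and $\Theta=1$.

Under the tilt by $e^{\gamma S}$, the process $x$ has drift $\alpha$. Condition on the path up to time $s$. Each of $v_sB_sh_s$, $v_mJ$ and $v_mB_mh_m$ then has conditional mean $a^{-1}e^{\gamma S_s-\gamma^2s/2}B_s\,\pi$, for some $\pi$ with
$$p_{n-s}(x_s-2L)\le\pi\le(1+m^{-3})\,p_{n-s}(x_s+2L).$$
For the upper bound, note that the unit bridges between $s$ and $m$ are independent of the values at integers. They all stay above $-L$ with probability at least $1-me^{-2L^2}$.

Now $e^{\gamma S_s-\gamma^2s/2}=e^{2S_s-2s}e^{\alpha x_s-\alpha^2s/2}$. Up to $O(1/m)$, both errors are therefore at most
$$\mathbb E^0\Big[B_s\,a^{-1}e^{\alpha x_s-\alpha^2s/2}\big(p_{n-s}(x_s+2L)-p_{n-s}(x_s-2L)\big)\Big]\le CL\,\mathbb E^0B_s(1+\alpha_-|x_s|).$$
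Here we used (3) and $2|\alpha|L-\alpha_+^2s/2\le2$. Together with (5), this proves (6).

**Summation.** Apply (6) along $R,R^2,R^4,\dots$, up to the last term not exceeding $\sqrt n$, and then to $n$. For $R\le\sqrt n$ this gives
$$\mathbb E\big[|I_n-I_R|;\mathcal E_R\big]\le CR^{-1/3}+C\alpha_-\log t\,\log R.\tag{7}$$
For fixed $R$, admissibility makes the last term tend to zero.

Take $f=1$. Since $\mathbb EI_R\le CR$, (4) and (7) give
$$\mathbb P(I_n>R^5)\le C/R.\tag{8}$$
This also holds for $R>\sqrt n$, because then $h_n(x_n)\le CR^4$ on $\mathcal E_R$.

### 2.4 Proof of Proposition 3

Return to the Ginibre matrix. By (Q3) and the identity $\sum_{j\le N}\mathbb E\log\Gamma_j=N\log N-N+\frac12+o(1)$, we have $\mathbb EY(0)\to\sqrt2/4$. The same limit holds uniformly in the bulk, where $\mathbb EY$ is radial with exponentially small Laplacian.

The moment formula at $z=0$ now gives
$$N^{q^2/8}c_qe^{-q/4}\sim e^{\mathcal L_N(\gamma)}\sim e^{\mathcal L_M(\gamma)+\gamma^2n/2}\,r_0^{-\gamma^2/2}.$$
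With $\bar Y_0=Y_0-\sqrt2/4$, it follows that
$$\mu_N=(1+o(1))\,r_0^{\gamma^2/2}e^{\gamma\bar Y_0}\cdot v_n\Theta_0h_n(x_n)\,dz.\tag{9}$$

The test function of $Y_0(z)-Y_0(w)$ has supremum $O(|z-w|)$. It is the sum of a bulk-supported function with Dirichlet energy $O(|z-w|)$ and a function with Lipschitz constant $O(|z-w|)$. The determinantal variance formula gives
$$\operatorname{Var}\sum f(\lambda_i)\le\operatorname{Lip}(f)^2\operatorname{Var}\operatorname{tr}A=\operatorname{Lip}(f)^2 .$$
So (1) and chaining apply to $Y_0$ as well. By (Q3), $Y_0(0)$ has bounded exponential moments. Hence $(\bar Y_0,S_R)$ is tight in $C(K)^2$, and $\sup_KY_0$ has a bounded exponential moment.

Each circle average is close in $L^2$ to a smooth average, by (1). Thus (Q1) identifies the limit of $(\bar Y_0,S_R)$ in terms of the circle averages of $G_0$, jointly with the smooth averages.

By (4) and (7), the second factor in (9) may be replaced by $v_Rh_R(x_R)\,dz$. The error vanishes in probability as $N\to\infty$ and then $R\to\infty$. For fixed $R$, the resulting measure converges in law to
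$$(2s-X_s+\phi)_+\,e^{2X_s-2s}\,dz,\qquad X=G_0,\quad s=R-\log r_0,$$
where $\phi$ is a continuous random function not depending on $R$. By (Q2) this tends to $\mathcal M(G_0)$. The approximation is the same for all admissible sequences, so the convergence is joint.

The fractional moment bound follows from (8), (9) and Hölder's inequality. The event on which the coupling in (Q3) fails is harmless, since $\mathbb E\mu_N(K)\le N$. ∎

## 3. Comparison with the Ginibre ensemble

The symbols local to Section 2 are not used again. Put $X=A-z$ and $\eta=u/N$, and define
$$D=\det(XX^*+\eta^2),\qquad \ell(z,u)=\tfrac12\log D+\tfrac N2\psi(z).$$
Thus $Y=\sqrt2\,\ell(\cdot,0)$. Further, let
$$H=(XX^*+\eta^2)^{-1},\quad\tilde H=(X^*X+\eta^2)^{-1},\quad R=X^*H,\quad g_a=\eta H_{aa},\quad\tilde g_a=\eta\tilde H_{aa}.$$
If $s_j/N$ are the singular values of $X$, then
$$m(z,u):=\partial_u\ell=\frac1N\sum_ag_a=\sum_j\frac u{u^2+s_j^2}.$$

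Let $b_k$ be the sum of the squared moduli of the minors of $X$ of size $N-k$. Let $W$ have independent standard complex Gaussian entries. Expansion in minors, as in [CFG], gives
$$D=\sum_k\eta^{2k}b_k,\qquad\mathbb E_W|\det(X+hW)|^2=\sum_kk!\,h^{2k}b_k.\tag{10}$$
The $k$th term of the second sum is the mean square of the part of degree $k$ in $W$. The first identity shows that $\log D$ is subharmonic in $z$, so $\Delta_z\ell\ge-2N$.

Fix a small $\delta>0$ and let $\rho_\delta(u)=\delta^{-1}e^{1-u/\delta}1_{u\ge\delta}$. We use two kinds of *coordinates* of the field $\ell$.

- *Linear:* $\Lambda=\int\varphi(z)\,\ell(z,\delta)\,dz$, where $\varphi$ is a smooth probability density supported in $K$.
- *Exponential:* $\Lambda=q^{-1}\log\big(c_N\iint f\chi^{N^{0.95}}e^{q\ell}\rho_\delta\,du\,dz\big)$. Here $q=q_N\in[2,3]$, the constant $c_N>0$ is arbitrary, and $f>0$ is smooth. The smooth cutoff $0\le\chi\le1$ is supported inside $K$, and $\{\chi=1\}$ is a disc $K_0$.

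Each coordinate has a Gibbs average $\langle\cdot\rangle$ over $(z,u)$. In the linear case it has density $\varphi$, with $u=\delta$. In the exponential case its density is proportional to the integrand.

Let $\mathcal F(\ell)=\Psi(\Lambda_1,\dots,\Lambda_k)$, where $\Psi$ and all its derivatives are bounded. Different coordinates may use different values of $\delta$.

**Proposition 7.** Let $\zeta$ be an independent standard real normal. If the values of $\delta$ are small enough, then
$$\mathbb E\mathcal F\big(\ell_A+\tfrac12\zeta\psi+\tfrac\kappa4\psi^2\big)-\mathbb E\mathcal F\big(\ell_{\rm Gin}+\tfrac12\sqrt{1+\kappa}\,\zeta\psi\big)\to0 .$$

### 3.1 Resolvent bounds

Let $\mu_\theta$ be the mixture that gives weight $\theta$ to the law of $\xi$ and weight $1-\theta$ to the standard complex Gaussian. A *hybrid* is a matrix with independent entries, each distributed as $N^{-1/2}$ times some $\mu_\theta$. A bounded number of its entries may instead be frozen at arbitrary values.

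We write "w.o.p." for probability $1-O(N^{-C})$ for every $C$, uniformly over hybrids. The letter $\varepsilon$ denotes an arbitrarily small positive exponent.

**Lemma 8.** W.o.p., $g_a+\tilde g_a\le C$ for all $a$, all $z\in K$ and all $\eta\ge N^{\varepsilon-1}$. The constant does not depend on $\varepsilon$. The bound on $\tilde g_a$ persists if boundedly many rows of $X$ are replaced by zero.

*Proof.* It suffices to treat $\eta\le1$. Resolvents are polynomially Lipschitz in $(z,\eta)$, so w.o.p. statements at fixed points hold simultaneously. Let $c=\min_K\psi/25$.

Let $x$ be row $a$ of $X$, and let $X'$ be $X$ with that row replaced by zero. The Schur complement formula and interlacing give
$$1/g_a=\eta+xQx^*,\qquad Q=\eta(X'^*X'+\eta^2)^{-1},\qquad \operatorname{tr}Q=Nm+O(1/\eta).$$
The matrix $Q$ is independent of $x$, and $\|Q\|\le N^{1-\varepsilon}$.

*Step 1: w.o.p., $m\ge c$ implies the asserted bounds.* Condition on the set $I$ of non-frozen entries of the row with $|\sqrt NA_{ab}|\le C_0$, and on the other entries. If $C_0$ is large and $\operatorname{tr}Q\ge cN/2$, Hoeffding's inequality gives $\sum_IQ_{bb}\ge\operatorname{tr}Q/2$ w.o.p. The conditional mean of $xQx^*$ is then bounded below.

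Talagrand's inequality for the convex function $\|xQ^{1/2}\|$ now gives $xQx^*\ge c'$ w.o.p. The same argument applies to columns. It also applies to the remaining rows and columns after boundedly many have been replaced by zero.

*Step 2: w.o.p., $m\ge c$ implies $m\ge2c$.* Call $a$ exceptional if row or column $a$ of $A$ has a frozen entry or an entry larger than $N^{-1/10}$. By the fourth moment bound, w.o.p. there are at most $N^{1/2}$ exceptional indices.

For the other indices we use [EKYY, Lemma 3.8]. W.o.p., a quadratic form in the truncated entries differs from its mean by at most
$$N^{o(1)}\big(N^{-1/10}\max|Q_{bc}|+N^{-1}\|Q\|_{HS}\big).$$
This is $o(1)$ by Step 1. Bernstein's inequality handles the linear term, and truncation changes the means and variances negligibly. Hence $xQx^*=m+|z|^2Q_{aa}+o(1)$.

The same argument for column $a$ of $X'$ gives $1/Q_{aa}=\eta+m+o(1)$. Averaging over $a$, we obtain
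$$m\Big(\eta+m+\frac{|z|^2}{\eta+m}\Big)=1+o(1).$$
So $m(\eta+m)\ge\psi(z)-o(1)$, which gives $m\ge2c$.

At $\eta=1$, the non-exceptional rows satisfy $g_a\ge(1+\|x\|^2)^{-1}\ge1/10$ w.o.p., so $m\ge2c$. Continuity in $\eta$ finishes the proof. ∎

Since $\eta g_a$ increases with $\eta$, Lemma 8 gives $g_a,\tilde g_a,m\le C(1+N^\varepsilon/u)$. The singular value decomposition gives
$$|R_{ba}|\le C\int_\eta^\infty\sqrt{g_a\tilde g_b}\,\frac{d\eta'}{\eta'},\qquad\|R\|_1\le CN\int_\eta^\infty m\,\frac{d\eta'}{\eta'}.$$
Therefore w.o.p., for all $u\ge\delta$, the entries of $R$, $\eta H$ and $\eta\tilde H$ are at most $N^\varepsilon$, and $\|R\|_1\le N^{1+\varepsilon}$. The entries are always at most $N/\delta$.

Let $\partial_{ab}$ be the Wirtinger derivative in $A_{ab}$. Every entry derivative of $\ell$ is a polynomial in the entries just bounded and their conjugates. In particular,
$$\partial_{ab}\ell=\tfrac12R_{ba},\qquad\partial_{cd}R_{ba}=-R_{bc}R_{da},\qquad\bar\partial_{ab}R_{ba}=g_a\tilde g_b.\tag{11}$$

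Call a function of $A$ *tame* if it and each of its entry derivatives have all moments $O(N^\varepsilon)$, uniformly over hybrids. For a deterministic shift $\phi(z)$, the function
$$T(A)=\mathcal F(\ell_A+\phi)$$
is tame and invariant under unitary conjugation. Gibbs averages of polynomials in the resolvent entries are also tame. These bounds are uniform in $\phi$.

By Taylor's formula, changing the law of one entry changes the mean of a tame function by $O(N^{-3/2+\varepsilon})$. Hence:

> (∗) Boundedly many rows and columns can be made Gaussian, and boundedly many entries set to zero, at a cost $O(N^{-1/2+\varepsilon})$.

For the rest of this section, $A$ has iid entries with law given by $\mu_\theta$. We write $A^0$ for $A$ with the entry $A_{12}$ set to zero.

### 3.2 Approximate unitary invariance

**Lemma 9.** (a) If $j\ne k$, then $\mathbb E\,\partial_{12}^j\bar\partial_{12}^kT(A^0)=O(N^{-1+\varepsilon})$.

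(b) Let $h_A(X_1,\dots,X_p;X_1',\dots,X_p')$ be linear in the matrices $X_i$, antilinear in the $X_i'$, and tame on matrix units. Suppose it is invariant under simultaneous unitary conjugation of $A$ and all its arguments. Then, for distinct indices $a_1,b_1,\dots,a_p,b_p$,
$$\mathbb Eh(E_{12},\dots;E_{12},\dots)=\sum_{\pi,\sigma\in S_p}\mathbb Eh\big((E_{a_ib_i})_i;(E_{a_{\pi i}b_{\sigma i}})_i\big)+O(N^{-1/2+\varepsilon}).$$

*Proof.* (a) Conjugating by a phase in coordinate $a$ multiplies each derivative of $T$ by a power of that phase. Call this power the charge at $a$.

If the charge is nonzero and the entries in row and column $a$ are Gaussian or zero, the mean of the derivative vanishes. By (∗), the mean is $O(N^{-1/2+\varepsilon})$ for every hybrid whose frozen entries are zero.

Our derivative has nonzero charge at both $1$ and $2$. Make row and column $1$ Gaussian, one entry at a time. The entries with both indices in $\{1,2\}$ cost $O(N^{-3/2+\varepsilon})$.

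Every other step costs $N^{-3/2}$ times means of third derivatives in that entry, plus $O(N^{-2+\varepsilon})$. These derivatives still have nonzero charge at $2$. So each such step costs $O(N^{-2+\varepsilon})$, and the final mean is zero.

(b) By exchangeability take $(a_1,b_1)=(1,2)$. By (∗), make the $2p$ rows and columns Gaussian. On matrices with rows in $\{a_i\}$ and columns in $\{b_i\}$, the form $\mathbb Eh$ is then invariant under $U(p)\times U(p)$.

By Schur–Weyl duality, $\mathbb Eh$ is a linear combination of the contractions that pair row indices by $\pi$ and column indices by $\sigma$. The left side is the sum of the coefficients. Each term on the right is one coefficient. ∎

### 3.3 A Taylor expansion without loss

By (10), the Hermitian form $\beta(X_1,X_2)=\partial_{X_1}\bar\partial_{X_2}D/D$ is positive semidefinite. By (11), its diagonal values are $\beta_{ab}=|R_{ba}|^2+g_a\tilde g_b$.

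**Lemma 10.** For every $p$, we have $\mathbb E\,m(z,1)^p\le C_p$ and $\mathbb E\langle\beta_{12}^p\rangle\le C_{p,\delta}$.

*Proof.* Let $\eta=1/N$. Delete $p$ rows of $X$, and let $g_a'$ be the analogue of $g_a$ for the remaining matrix. Interlacing gives $m\le p+N^{-1}\sum g_a'$. Also
$$g'_a\le\min\big(g_a,\,1/(Nd_a^2)\big),$$
where $d_a$ is the distance from row $a$ to the span of the other remaining rows.

Let $\Pi$ project onto a $(p+1)$-dimensional subspace of the kernel of those other rows. By Lemma 8, $\Pi_{bb}\le N^{\varepsilon-1}$ w.o.p. The multivariate Berry–Esseen theorem then gives
$$\mathbb P(Nd_a^2\le y)\le Cy^{p+1}+N^{-1/3}.$$
Since $g_a\le N^\varepsilon$ w.o.p., we get $\mathbb E(g_a')^p\le C_p$. This proves the first bound.

For the second, apply Lemma 9(b) to $\langle\prod_i\beta(X_i,X_i')\rangle$. Cauchy–Schwarz for $\beta$, followed by exchangeability, gives
$$\mathbb E\langle\beta_{12}^p\rangle\le(p!)^2\,\mathbb E\Big\langle\prod_i\beta_{a_ib_i}\Big\rangle+o(1)=(p!)^2\,\mathbb E\Big\langle\Big(N^{-2}\sum_{a,b}\beta_{ab}\Big)^p\Big\rangle+o(1).$$
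Moreover $N^{-2}\sum\beta_{ab}\le m/u+m^2$. It therefore suffices to bound the Gibbs moments of $m$.

For a linear coordinate, use the first bound and $m(z,\delta)\le m(z,1)/\delta$.

For an exponential coordinate, use $\partial_ue^{q\ell}=qm\,e^{q\ell}$ and $\partial_um\ge-m/u$. Integrate by parts in $u$; the boundary term at $\delta$ is nonpositive. This gives the deterministic inequality
$$q\langle m^{p+1}\rangle\le(p+1)\delta^{-1}\langle m^p\rangle,$$
and induction on $p$ finishes the proof. ∎

**Lemma 11.** Let $\tau(x)=\mathbb ET(A^0+xE_{12})$, and let $\tau_4$ be its Taylor polynomial of degree four at $0$. Then
$$|\tau(x)-\tau_4(x)|\le C\min(|x|^4,|x|^5),$$
with $C$ independent of $N$.

*Proof.* Let $|x|\le1$. Minors are affine in one entry. So adding $xE_{12}$ to $A^0$ multiplies $D$ by $1+y$, where
$$y=2\operatorname{Re}(xR_{21})+\beta_{12}|x|^2,\qquad|y|\le3|x|(1+\beta_{12}),\qquad1+y\ge|1+xR_{21}|^2 .$$

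We first show that $\mathbb E\log^{10}(1+y)\le C$ for fixed $z$ and $u=\delta$. This function is tame, so by (∗) we may make row and column $1$ Gaussian. The phase of $R_{21}$ is then uniform, and
$$\sup_{w\in\mathbb C}\int_0^{2\pi}\log_-^{10}|1+we^{i\vartheta}|\,d\vartheta<\infty .$$
This bounds the negative part. The proof of Lemma 10, at the fixed point $z$, bounds the positive part.

An exponential coordinate changes by $q^{-1}\log(1+s)$, where $s=\langle(1+y)^{q/2}\rangle-1$. A linear coordinate changes by $s=\frac12\langle\log(1+y)\rangle$. All averages here are taken at $A^0$.

Expand to fourth order in $y$. Each $s$ is then a polynomial of degree four in $(x,\bar x)$, with no constant term and with coefficients $O(\Xi)$, plus a remainder $O(|x|^5\Xi)$. Here $\Xi$ is the sum over the coordinates of $\langle(1+\beta_{12})^5\rangle$. For linear coordinates the average includes an extra factor $1+\log_-(1+y)$. By the preceding bounds, $\mathbb E\Xi^5\le C$.

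As a function of $(s_1,\dots,s_k)$, the quantity $T$ is bounded, and it has bounded derivatives where all $|s_i|\le1/2$. Its fourth-order Taylor remainder is therefore $O(|s|^5)$ everywhere.

Substituting the expansions of the $s_i$ proves the claim for $|x|\le1$. It also shows that $\tau_4$ has bounded coefficients. Since $\tau$ is bounded, the claim for $|x|>1$ follows. ∎

### 3.4 The fourth cumulant

The derivative $\mathcal F'$ is a bounded linear combination of Gibbs averages. The second derivative $\mathcal F''$ is a bounded linear combination of products of two Gibbs averages and of Gibbs averages on the diagonal.

**Lemma 12.** Uniformly for $\|\phi\|_{C^1}\le\log N$,
$$\mathbb E\,\partial_{12}^2\bar\partial_{12}^2T=\mathbb E\big[\tfrac12\mathcal F''[\psi\otimes\psi]-\mathcal F'[\psi^2]\big]+o(1).$$

*Proof.* For distinct $a,b,c,d$, Lemma 9(b) with $p=2$ shows that the left side equals
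$$2\,\mathbb E(\bar\partial_{ab}\bar\partial_{cd}+\bar\partial_{ad}\bar\partial_{cb})\,\partial_{ab}\partial_{cd}T+o(1).$$
For tame $h$ and distinct entries $e,e'$, Taylor expansion in each entry in turn gives
$$\mathbb E\,\bar\partial_e\bar\partial_{e'}h=N^2\,\mathbb E[A_eA_{e'}h]+O(N^{-1/2+\varepsilon}).$$
Apply this and average over $a,b,c,d$. Quadruples with coinciding indices contribute $O(N^{-1+\varepsilon})$. Using (11), we obtain
$$\mathbb E\,\partial_{12}^2\bar\partial_{12}^2T=N^{-2}\,\mathbb E\big[\tfrac12\mathcal F''[\Gamma]-\mathcal F'[\Gamma|_{\rm diag}]\big]+o(1),$$
where
$$\Gamma=\operatorname{tr}AR\,\operatorname{tr}AR'+\operatorname{tr}ARAR' .$$
Here $R$ and $R'$ are evaluated at $(z,u)$ and $(z',u')$.

We have $AR=XR+zR$ and $XR=1-\eta^2H$. Hence w.o.p.
$$\operatorname{tr}AR=N\psi-um-2z\,\partial_z\ell,\qquad\operatorname{tr}ARAR'=zz'\operatorname{tr}RR'+O(N^{1+\varepsilon}).$$
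In particular $|\Gamma|\le N^{2+\varepsilon}$ w.o.p., so events of probability $N^{-1/2}$ can be discarded. We show that all terms except $N^2\psi(z)\psi(z')$ contribute $O(N^{2-c})$.

*A crude bound on $\ell$.* For Ginibre matrices, $\mathbb E\ell(z,\delta)=O(\log N)$. The lower bound holds because $\ell(z,\delta)\ge\ell(z,0)$. The upper bound follows from (10), the moment formula and Jensen's inequality.

Replacing all $N^2$ entries changes this mean by $O(N^{1/2+\varepsilon})$. The Efron–Stein inequality gives $\operatorname{Var}\ell(z,\delta)\le N^{1+\varepsilon}$. Also $|\nabla_z\ell|\le N^{1+\varepsilon}$ w.o.p. Chebyshev's inequality on a net of mesh $N^{-1/10}$ now gives
$$\sup_K|\ell(\cdot,\delta)|\le N^{0.91}$$
with probability at least $1-N^{-1/2}$.

Since $m\le C(1+N^\varepsilon/u)$ and $\delta$ is small, the region $u>N^{2\varepsilon}$ has superpolynomially small Gibbs mass. This disposes of the term $um$. By the crude bound, the region $\chi<1/2$ is equally negligible. Elsewhere the weight $f\chi^{N^{0.95}}e^{q\phi}$ has logarithmic gradient $O(N^{0.95})$.

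*The gradient.* For an exponential coordinate, integrate by parts in $z$ and use $\Delta_z\ell\ge-2N$. This gives
$$q\langle|\nabla\ell|^2\rangle\le3N+CN^{0.95}\langle|\nabla\ell|\rangle .$$
For a linear coordinate, put $\tilde\ell=\ell+N^{0.91}\ge0$ and use
$$\int\varphi|\nabla\ell|^2=\tfrac12\int\tilde\ell^2\Delta\varphi-\int\varphi\,\tilde\ell\,\Delta\ell .$$
In both cases $\langle|\nabla\ell|^2\rangle\le CN^{1.91}$.

*The diagonal term.* We have $\operatorname{tr}R^2=-2\partial_z^2\ell$. One more integration by parts gives $\langle z^2\operatorname{tr}R^2\rangle=O(N^{1.91})$.

*The product terms.* With $X'=A-z'$, we have $(z-z')RR'=R(X'R')-(RX)R'$. Therefore
$$|z-z'|\,|\operatorname{tr}RR'|\le\|R\|_1+\|R'\|_1\le N^{1+\varepsilon}.$$
This handles the pairs with $|z-z'|\ge N^{-0.97}$.

By the sub-mean-value inequality on discs of radius $N^{-0.95}$, each Gibbs measure has density at most $CN^{1.9}$ in $z$. The remaining pairs therefore have mass $O(N^{-0.04})$, and on them $|\operatorname{tr}RR'|\le N^{2+\varepsilon}$. ∎

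### 3.5 Proof of Proposition 7

The derivative of $\mathbb E_\theta T$ in $\theta$ is a sum over entries. Each term is the change in the mean when that entry is switched from the Gaussian law to the law of $\xi$. The diagonal entries contribute $O(N^{-1/2+\varepsilon})$ in total. By exchangeability, each other entry contributes the same as $A_{12}$.

Apply Lemma 11. The total remainder is at most
$$C\,\mathbb E\min\big(|\xi|^4,N^{-1/2}|\xi|^5\big)+o(1),$$
which tends to zero by dominated convergence.

The terms of degree at most two cancel. By Lemma 9(a), the terms of degree three and the unbalanced terms of degree four contribute $o(1)$. By (∗) and Lemma 12, the remaining term gives
$$\frac d{d\theta}\mathbb E_\theta T=\mathbb E_\theta\Big[\frac\kappa8\mathcal F''[\psi\otimes\psi]-\frac\kappa4\mathcal F'[\psi^2]\Big]+o(1).$$

Now take $\phi=\frac12\sqrt{1+\kappa(1-\theta)}\,\zeta\psi+\frac{\kappa\theta}4\psi^2$. The event $\|\phi\|_{C^1}>\log N$ is negligible. By the heat equation, the dependence of $\phi$ on $\theta$ contributes exactly the negative of the displayed expectation. Integrating over $\theta\in[0,1]$ proves the proposition. ∎

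## 4. Proofs of the main results

### 4.1 Removing the regularisation

**Linear coordinates.** We have
$$0\le\ell(z,\delta)-\ell(z,0)\le m(z,1)\big[\delta^2+\log(1+\delta^2/s_{\min}^2)\big].$$
By Lemma 10 and (Q4), the right side has mean at most $C\sqrt\delta+o(1)$ on $\{s_{\min}>N^{-B}\}$.

On the complement, use Cauchy–Schwarz and the bound $\mathbb E\int_K(\ell(z,\delta)^2+\ell(z,0)^2)\,dz\le N^3$. That bound follows from the local square integrability of the logarithm. For every entry law under consideration, we obtain
$$\lim_{\delta\to0}\limsup_N\mathbb E\int_K|\ell(z,\delta)-\ell(z,0)|\,dz=0.\tag{12}$$

**Exponential coordinates for Ginibre matrices.** Write $\mu_N=c_Ne^{q\ell(z,0)}dz$. Let $\|\cdot\|_r$ be the norm of $L^r(K,c_N\,dz)$, and put $e_k=N^{-2k}b_ke^{N\psi}$. We claim that, for some $p\in(0,1)$,
$$\mathbb E\|e_k\|_{q/2}^p\le(C^k/k!^2)^p,\qquad1\le k\le N.\tag{13}$$

Let $\mathcal P(W)=\det(A-z+\sqrt k\,W/N)\,e^{N\psi/2}$, and let $\mathcal P_k$ be its part of degree $k$ in $W$. Then
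$$k!\,k^k\|e_k\|_{q/2}\le\mathbb E_W\|\mathcal P_k\|_q^2\le C^k\big(\mathbb E_W\|\mathcal P_k\|_q^{2p}\big)^{1/p}\le C^k\big(\mathbb E_W\|\mathcal P\|_q^{2p}\big)^{1/p}.$$
The first inequality is (10) with Minkowski's inequality. The second is the equivalence of moments of Banach-valued Gaussian polynomials of degree $k$ [LT, §3.2]. The third is Cauchy's estimate for $w\mapsto\mathcal P(wW)$ on $|w|=1/2$, combined with subharmonicity of $\|\mathcal P(wW)\|_q^{2p}$ and rotation invariance of $W$.

The matrix $A+\sqrt k\,W/N$ has the law of $\sqrt{1+k/N}\,A$. Rescaling $z$ gives
$$\mathbb E\|\mathcal P\|_q^{2p}\le Ce^{kp}\,\mathbb E\mu_N(K)^{2p/q}.$$
So Proposition 3 implies (13).

By (10) and (13), the norm of $e^{2\ell(z,u)}-e^{2\ell(z,0)}$ in $L^{q/2}(c_N\,dz\,\rho_\delta\,du)$ has $p$th moment at most
$$\sum_{k\ge1}(Ck\delta)^{2kp}(C^k/k!^2)^p\le\sum_{k\ge1}(C'\delta^2)^{kp}.\tag{14}$$
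This tends to zero with $\delta$, uniformly in large $N$.

### 4.2 Proof of Theorem 1

For an exponential coordinate, write $Z^\delta=e^{q\Lambda}$, with the shifts of Proposition 7 included. Let $Z^0$ be its unregularised version.

On the Ginibre side, Proposition 3, (12) and (14) determine the joint limit of all coordinates as $N\to\infty$ and then $\delta\to0$. The limiting field is $G_0+\sqrt{(1+\kappa)/2}\,\zeta\psi$, which has the law of $G_{\kappa+1}$. Both $Z^\delta$ and $Z^{2\delta}$ converge to $\int_{K_0}f\,d\mathcal M(G_{\kappa+1})\in(0,\infty)$.

By Proposition 7, the coordinates of $A$ have the same joint limit. By (10) and $q\ge2$, the mass $Z^\delta$ is convex and increasing in $\delta^2$. Hence
$$0\le Z^\delta-Z^0\le\tfrac13(Z^{2\delta}-Z^\delta).$$
This inequality and (12) remove the regularisation for $A$. Since $f$ and $K_0$ are arbitrary,
$$\big(e^{\gamma\zeta\psi/\sqrt2}\mu_N,\ \bar Y+\zeta\psi/\sqrt2\big)\Longrightarrow\big(\mathcal M(G_{\kappa+1}),\,G_{\kappa+1}\big).$$
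The field is tested here against a countable dense family of functions that includes the prescribed ones.

It follows that $(\mu_N,\bar Y)$ is tight. Let $(\mu,X)$ be a subsequential limit; it is independent of $\zeta$. Dividing characteristic functions shows that $X$ has the law of $G_\kappa$. Moreover
$$e^{\sqrt2\zeta\psi}\mu=\mathcal M(X+\zeta\psi/\sqrt2)=e^{\sqrt2\zeta\psi}\mathcal M(X),$$
so $\mu=\mathcal M(X)$. The limiting measure is thus the same function of the limiting field for every admissible sequence. This gives the joint convergence. ∎

### 4.3 Proof of Corollary 2

(a) Put $u=(2t-Y)/\sqrt t$. The explicit form of $\mathcal N_\gamma$ gives
$$Z_N(\lambda)=e^{\lambda u-\lambda^2/2+o(1)}Z_N(0),$$
uniformly on $K$ and for bounded $\lambda$. Also
$$e^{\lambda^2/2}F(\lambda)=\sqrt{2/\pi}\int_0^\infty e^{\lambda u}\,ue^{-u^2/2}\,du .$$
By Theorem 1 and Skorokhod's representation, we may assume almost sure convergence for all rational $\lambda$. The continuity theorem for Laplace transforms then gives the marked limit. For $f\ge0$, the function $\lambda\mapsto\int fe^{\lambda u}\,dZ_N(0)$ is convex, so its convergence is locally uniform. This gives convergence of the curve.

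(b) Let $\gamma=2+\epsilon$, where $\epsilon=1/(\omega\log t)$ and $\omega\to\infty$ arbitrarily slowly. By the asymptotics of $F$, Theorem 1 gives
$$t^{3/2}\epsilon^2N\int_Ke^{\gamma(Y-2t)}\,dz\Longrightarrow V_K\in(0,\infty),\tag{15}$$
where $V_K$ does not depend on $\omega$.

By subharmonicity, $e^{\gamma Y(z)}\le CN\int_{B(z,N^{-1/2})}e^{\gamma Y}$. Applying (15) on a larger disc gives
$$\max_KY\le2t-\tfrac34\log t+\log\log t+\log\omega+O_P(1).$$

Next apply (15) jointly at $\epsilon$ and $2\epsilon$. The ratio of the second integral to the first tends to $1/4$. This ratio is at most $e^{\epsilon(\max_KY-2t)}$. Hence $\max_KY\ge2t-2\omega\log t$ with probability tending to one. Both bounds follow because $\omega$ is arbitrary.

(c) Let $\nu_N$ be the image of the measure $Nt^{3/2}(\log t)^{-2}e^{2(Y-2t)}1_K\,dz$ under $z\mapsto(2t-Y(z))/\log t$.

Suppose the extension held. Then (15) would hold jointly for $\epsilon=s/\log t$, $0<s<c$. The Laplace transform of $\nu_N$ would converge to $V_K/s^2$ on that interval. Thus $\nu_N$ would converge in law to $V_K\,y1_{y>0}\,dy$.

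But (b) shows that $\nu_N((0,\frac12))=0$ with probability tending to one. This is a contradiction. ∎
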